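# Newton above irregular Hodge for exponential sums in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne expected the irregular Hodge filtration to bound the $p$-adic valuations of the Frobenius eigenvalues of exponential sums. We prove this for every regular function on a smooth quasi-projective variety over a number field, at all but finitely many primes. The result follows from a theorem in characteristic $p$ that holds for every $p$ and needs no lifting. That theorem also allows multiplicative twists and additive characters of any $p$-power order. The proof bounds the cohomology lengths of quotients by a Nygaard filtration with fractional indices.

## 1. Introduction

Deligne [De] defined the irregular Hodge filtration on the twisted de Rham cohomology $H^*_{\rm dR}(U,d+df)$ of a curve. He suggested that it should control the $p$-adic valuations of Frobenius eigenvalues. Yu [Yu] defined the filtration in all dimensions. Esnault, Sabbah and Yu proved its $E_1$-degeneration, and they record Deligne's expectation in [ESY, Introduction].

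The best previous results are the following.

- For $f=0$ and $U$ proper, the statement is Katz's conjecture, proved by Mazur and Ogus [Ma, BO]; see also Nygaard [Ny].
- Adolphson and Sperber proved it for nondegenerate functions on tori and affine spaces [AS1], and treated multiplicative twists in [AS2]. Liu and Wei [LW] treated characters of $p$-power order on tori.
- Kramer-Miller proved it for curves when $p\ge3$ [KM1], and extended his bound to all finite characters on curves [KM2].
- Particular families are known, such as Kloosterman moments [FSY] and certain hypergeometric sums [QX].

To my knowledge, no result for general varieties of dimension at least two was known.

### Setting

Let $k=\mathbb F_q$ with $q=p^\nu$. Let $X/k$ be smooth projective of pure dimension $N$, let $D$ be a strict normal crossing divisor, and put $U=X\setminus D$. Fix an effective divisor $P$ supported on $D$ and a Witt vector $f=(f_0,\dots,f_{m-1})$ with
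$$f_j\in\Gamma\bigl(X,\mathcal O(\lfloor p^{-e_j}P\rfloor)\bigr),\qquad e_j=m-1-j.$$
We assume that $f$ is **clean** (cf. Kato [Ka]), meaning that
$$\tau=\sum_j f_j^{\,p^{e_j}-1}df_j\in\Gamma\bigl(X,\Omega^1_X(\log D)(P)\bigr)$$
vanishes at no point of $P$. For $m=1$ we have $\tau=df$. In that case cleanness holds, for example, if $f$ is a morphism $X\to\mathbb P^1$ whose pole divisor $P$ has multiplicities prime to $p$.

Fix also a unit $g$ on $U$ with divisor $\Delta$, a number $\alpha\in\frac1{q-1}\mathbb Z$, and a faithful character $\psi:\mathbb Z/p^m\to\overline{\mathbb Q}_p^\times$. Let $\mathcal E_\alpha$ be the Dwork–Kummer overconvergent $F$-isocrystal on $U$, recalled in §2. By the trace formula [EL], its compactly supported cohomology computes the sums
$$\sum_{x\in U(\mathbb F_{q^r})}[\operatorname{Nm}g(x)]^{(q-1)\alpha}\,\psi(\operatorname{Tr}f(x)),$$
where $[\,\cdot\,]$ is the Teichmüller lift.

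Put $\mathrm{Fil}^\alpha_w=\mathcal O_X(\lfloor wP+\alpha\Delta\rfloor)$ for real $w\ge0$, and $\mathrm{Fil}^\alpha_w=0$ for $w<0$. Let $\mathrm{gr}^\alpha_w=\mathrm{Fil}^\alpha_w/\mathrm{Fil}^\alpha_{<w}$. Define
$$\mathrm{Gr}^\lambda_\alpha=\bigl(\Omega^i_X(\log D)\otimes \mathrm{gr}^\alpha_{i-\lambda},\ \tau\wedge\bigr)_{i\ge0},\qquad h^n_\lambda(\alpha)=\dim_k\mathbb H^n(X,\mathrm{Gr}^\lambda_\alpha).$$
For $m=1$ and $\alpha=0$, these complexes are the graded pieces of Yu's filtration. The *Hodge slopes* of $\alpha$ in degree $n$ are the numbers $\lambda$, counted with multiplicity $h^n_\lambda(\alpha)$. By Lemma 3 they form a finite multiset in $[0,N]$. Let $\mathrm{Low}_\alpha(t)$ be the sum of the $t$ smallest, and $\mathrm{High}_\alpha(t)$ the sum of the $t$ largest.

### Results

**Theorem 1.** *Fix $n$. Let $s_1\le\dots\le s_\beta$ be the valuations of the Frobenius eigenvalues on $H^n_{\rm rig}(U,\mathcal E_\alpha)$, normalized so that $q$ has valuation $1$. Then $\beta\le\sum_\lambda h^n_\lambda(p^j\alpha)$ for all $j\ge 0$, and for $1\le t\le\beta$,*
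$$s_1+\dots+s_t\ \ge\ \frac1\nu\sum_{j=0}^{\nu-1}\mathrm{Low}_{p^j\alpha}(t),\qquad s_{\beta-t+1}+\dots+s_\beta\ \le\ \frac1\nu\sum_{j=0}^{\nu-1}\mathrm{High}_{p^j\alpha}(t).$$

For $\alpha=0$, the first inequality says that the Newton polygon lies on or above the irregular Hodge polygon. If $\beta=\sum_\lambda h^n_\lambda(0)$, the two inequalities force the endpoints to agree. Poincaré duality [Ke] gives the corresponding bounds with compact supports.

**Theorem 2.** *Let $U$ be a smooth quasi-projective variety over a number field $K$, and let $f\in\mathcal O(U)$. For all but finitely many primes $\mathfrak p$ and all $n$, the Newton polygon of $H^n_{\rm rig}(U_{\mathfrak p},\mathcal L_\psi(f))$ lies on or above the irregular Hodge polygon of $H^n_{\rm dR}(U,d+df)$, and the endpoints agree. The same holds with compact supports.*

Here $U_{\mathfrak p}$ is the reduction of a fixed model, and $\mathcal L_\psi(f)$ is $\mathcal E_0$ for $m=1$. At a prime of clean reduction where the Hodge numbers jump, Theorem 1 still applies with the Hodge numbers of the special fiber. We do not prove the bound by those of the generic fiber at such primes.

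### Method

As in Yang's work [Ya] on Hodge–Witt polygons, a polygon is encoded by its cut sums $\sum_\lambda(a-\lambda)_+h_\lambda$, where $x_+=\max(x,0)$, and these sums are compared with the degree-$n$ cohomology lengths of Nygaard quotients. The lengths are subadditive along iterates of Frobenius, and minors turn them into valuations.

The new ingredient is a Nygaard filtration with fractional index $a$ for twisted de Rham complexes (Proposition 4). We build it from Dwork's growth conditions, as used in [AS1], and the décalage of Berthelot–Ogus [BO, §8].

## 2. Lattices with growth conditions

### Constants

Normalize $v(p)=1$ and put $\rho=1/(p-1)$, so that $p\rho=\rho+1$. Let $O=W(k)\otimes_{\mathbb Z_p}O_0$, where $O_0$ is the ring of integers of a finite totally ramified extension of $\mathbb Q_p$ containing the values of $\psi$. Frobenius acts on $O$ and fixes $O_0$.

Let $\varpi\in O_0$ be a uniformizer and put $\delta=v(\varpi)$. We take $O_0$ ramified enough that $w$ and $\rho w/p$ lie in $\delta\mathbb Z$ for every jump $w$ of every $\mathrm{Fil}^\alpha$. For $a\in\delta\mathbb Z$ and a lattice $\Lambda$, we write $p^a\Lambda=\varpi^{a/\delta}\Lambda$.

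Let $E(t)$ be the Artin–Hasse exponential. Let $\gamma_j\in O_0$ be the root of $\sum_i t^{p^i}/p^i$ with $E(\gamma_j)=\psi(p^j)^{-1}$. It has valuation $\rho p^{-e_j}$. Put
$$c_{j,l}=p^l\sum_{i\le l}\gamma_j^{p^i}/p^i=-p^l\sum_{i>l}\gamma_j^{p^i}/p^i,\qquad H_j(t)=\sum_{l\ge0}p^{-l}c_{j,l}\,t^{p^l}.$$
Then $H_j(t)-H_j(t^p)=\log E(\gamma_jt)$. In the first expression for $c_{j,l}$, the term $i=l$ dominates when $l\le e_j$. In the second, the term $i=l+1$ dominates when $l\ge e_j$. Hence
$$v(c_{j,l})=\rho w+(w-1)_+,\qquad\text{where } w=p^{l-e_j}.\tag{1}$$
Since $E(\gamma_j)^{p^{e_j}}=E(\gamma_{m-1})$, we also have $\gamma_j^{p^{e_j}}/\gamma_{m-1}\equiv1\pmod\varpi$.

### Local complexes

A *chart* is an affine open $V\subset X$ with étale coordinates $x_1,\dots,x_N$ such that:

- each component of $D$ meeting $V$ is defined by one coordinate, and the other coordinates are units;
- either $V\cap P=\emptyset$, or $\langle\xi,\tau\rangle$ generates $\mathcal O(P)$ on $V$ for some logarithmic vector field $\xi$.

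By cleanness, charts cover $X$.

Let $R$ be the $p$-complete étale $O[x]$-algebra lifting a chart $V$, with the Frobenius lift $\varphi(x_l)=x_l^p$. Write $\mathrm{Fil}^\alpha_w\Omega$ for the logarithmic forms on $R$ twisted by $\lfloor wP+\alpha\Delta\rfloor$, for $w\ge0$. Let $L_\alpha(0)$ be the $p$-adic completion of their union, and put $L_\alpha=L_\alpha(0)[1/p]$. For $b>0$ put
$$L_\alpha(b)=\Bigl\{\sum_w a_w\eta_w:\ \eta_w\in \mathrm{Fil}^\alpha_w\Omega,\ a_w\in O,\ v(a_w)\ge bw\Bigr\},$$
where $w$ runs over the jumps.

Choose a basis modulo $\varpi$ adapted to the filtration, and lift it. We obtain a topological basis $\{e\}$ of $L_\alpha(0)$ with *weights* $w(e)$, and
$$\sum a_ee\in L_\alpha(b)\iff v(a_e)\ge b\,w(e)\ \text{ for all }e.\tag{2}$$
Thus $L_\alpha(b)$ is closed in $L_\alpha(0)$ and is $\varpi$-adically complete. It is stable under $d$ and under multiplication by $L_0(b)$. For $b\in\{\rho,\rho/p\}$, sending $\varpi^{bw/\delta}\eta_w$ to the class of $\eta_w$ gives
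$$L_\alpha(b)/\varpi=\prod_w\Gamma\bigl(V,\Omega_X^\bullet(\log D)\otimes\mathrm{gr}^\alpha_w\bigr).\tag{3}$$

Choose lifts $\tilde f_j$ with the same pole bounds as $f_j$, and a lift $\tilde g$ that is a unit times a monomial. Put
$$\omega_\alpha=\alpha\,d\log\tilde g+\sum_{j,l}c_{j,l}\tilde f_j^{\,p^l-1}d\tilde f_j,\qquad\nabla=d+\omega_\alpha\wedge,\qquad\theta=\prod_jE(\gamma_j\tilde f_j),$$
$$\mu=\alpha\log\bigl(\varphi(\tilde g)/\tilde g^p\bigr)+\sum_j\bigl(H_j(\varphi\tilde f_j)-H_j(\tilde f_j^{\,p})\bigr).$$
Then
$$\omega_{p\alpha}-d\log\theta=\varphi\omega_\alpha-d\mu.\tag{4}$$
From (1) and the congruence $\varphi(\tilde f_j)^{p^l}\equiv\tilde f_j^{\,p^{l+1}}\pmod{p^{l+1}}$, we get
$$\omega_\alpha\in L_0(\rho),\qquad p\,\omega_\alpha\in L_0(p\rho),\qquad\mu\in L_0(\rho)\cap pL_0(\rho/p).\tag{5}$$
Moreover, $\theta$ is a unit of $L_0(\rho)$, and both $\theta-1$ and $\omega_{p\alpha}$ lie in $\varpi L_0(\rho/p)$. For $c\in\mathbb Z$, multiplication by $\tilde g^c$ identifies $L_{\alpha+c}$ with $L_\alpha$, together with its lattices and connection.

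When $\tilde f_j$ and $\tilde g$ are the coordinates of $\mathbb A^m\times\mathbb G_m$, we have $\mu=0$, so $\theta^{-1}\varphi$ is horizontal. Its $\nu$-th iterate, followed by multiplication by $\tilde g^{(q-1)\alpha}$, is the Frobenius of the Dwork–Kummer isocrystal. Its traces are given by Dwork's splitting lemma (see [LW] for $m>1$). The isocrystal $\mathcal E_\alpha$ is its pullback by $(f,g)$.

### The complex modulo $\varpi$

Put $M_\alpha(V)=(L_\alpha(\rho)/\varpi,\nabla)$. Let $z_j$ be the class of $\gamma_j\tilde f_j$ in $\prod_w\mathrm{gr}^0_w$. By (1), the differential of $M_\alpha$ is $d+\bar\omega\wedge$, where
$$\bar\omega=\alpha\,d\log g+\sum_j\sum_{l\le e_j}z_j^{p^l-1}dz_j.$$
So $M_\alpha(V)$ does not depend on the lifts.

All terms of $\bar\omega$ have weight at most $1$, and the weight-one part $\bar\tau$ is a nonzero constant multiple of $\tau$. Let $F^aM_\alpha$ consist, in degree $i$, of the factors with $i-w\ge a$. This is a filtration by subcomplexes. Its graded pieces are the $\mathrm{Gr}^\lambda_\alpha$, up to rescaling the differential.

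**Lemma 3.** *On a chart, $\mathrm{Gr}^\lambda_\alpha$ is acyclic for $\lambda<0$, and $M_\alpha/F^aM_\alpha$ is acyclic for $a\le0$.*

*Proof.* Both complexes vanish if $V\cap P=\emptyset$. Otherwise take $\xi$ as in the definition of a chart, and let $\iota_\xi$ be contraction with $\xi$. Multiplication by $\tau_\xi=\langle\xi,\bar\tau\rangle$ is a bijection $\mathrm{gr}^\alpha_w\to\mathrm{gr}^\alpha_{w+1}$ for $w>0$. Hence $\tau_\xi^{-1}\iota_\xi$ contracts $\mathrm{Gr}^\lambda_\alpha$ for $\lambda<0$.

Let $M^\oplus\subset M_\alpha$ be the direct sum of the factors in (3). Then $M^\oplus/F^a$ is a union of finite extensions of acyclic complexes, so it is acyclic. It remains to treat $M_\alpha/M^\oplus$.

The operator $\nabla_\xi=\nabla\iota_\xi+\iota_\xi\nabla=\mathrm{Lie}_\xi+\langle\xi,\bar\omega\rangle$ is null-homotopic, and so is $\nabla_{\xi^p}$. By Jacobson's formula, $\nabla_\xi^p-\nabla_{\xi^p}$ is multiplication by
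$$\langle\xi,\bar\omega\rangle^p+\xi^{p-1}\langle\xi,\bar\omega\rangle-\langle\xi^p,\bar\omega\rangle.$$
This expression is additive in $\bar\omega$, and $\alpha\,d\log g$ contributes zero. Recall Hochschild's identity $\xi^{p-1}(z^{p-1}\xi z)=z^{p-1}\xi^pz-(\xi z)^p$. It shows that $z^{p^l-1}dz$ contributes
$$(z^{p^l-1}\xi z)^p-(z^{p^{l-1}-1}\xi z)^p,$$
with the second term omitted when $l=0$. The sum telescopes to $\tau_\xi^p$.

Thus multiplication by $\tau_\xi^p$ on $M_\alpha/M^\oplus$ is both bijective and null-homotopic. So this complex is acyclic. ∎

## 3. The fractional Nygaard filtration

We have $R=\bigoplus_{0\le u_l<p}x^u\varphi(R)$. Using the basis $d\log x_I$ of forms, this splits $L_{p\alpha}$ and its filtration into parts indexed by $u\in(\mathbb Z/p)^N$.

Since $\lfloor\lfloor pc\rfloor/p\rfloor=\lfloor c\rfloor$, the map $p^{-i}\varphi$ is a bijection from $\mathrm{Fil}^\alpha_w\Omega^i$ onto the part $u=0$ of $\mathrm{Fil}^{p\alpha}_{pw}\Omega^i$. Therefore
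$$p^{-i}\varphi:\ L^i_\alpha(b)\xrightarrow{\ \sim\ }L^i_{p\alpha}(b/p)_{u=0}.\tag{6}$$
Modulo $\varpi$, the differential $d$ vanishes on the part $u=0$ and is acyclic on the other parts. This gives the Cartier isomorphism
$$\mathcal H^i\bigl(\Omega_X^\bullet(\log D)\otimes\mathrm{gr}^{p\alpha}_{pw},\,d\bigr)\cong\Omega_X^i(\log D)\otimes\mathrm{gr}^\alpha_w.$$
It is induced by the usual Cartier operator, so it does not depend on the chart.

Define subcomplexes of $L_{p\alpha}$ by
$$A^i=\{x\in p^iL^i_{p\alpha}(\rho/p):\nabla x\in p^{i+1}L^{i+1}_{p\alpha}(\rho/p)\},\qquad B^+=L_{p\alpha}(\rho),$$
$$\mathcal N^a=A\cap p^aB^+\qquad(a\in\delta\mathbb Z).$$
We have $\nabla\equiv d$ on $L_{p\alpha}(\rho/p)/\varpi$. So for $x\in A^i$, the class of $p^{-i}x$ in (3) is $d$-closed. Applying the Cartier operator to this class defines a Frobenius-semilinear map
$$\kappa:A\to M_\alpha .$$

**Proposition 4.** *On a chart, the following hold.*

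1. *The map $\kappa$ is a chain map. It induces quasi-isomorphisms $A/\varpi A\to M_\alpha$ and $\mathcal N^a/\varpi\mathcal N^{a-\delta}\to F^aM_\alpha$.*
2. *The complex $A/\mathcal N^a$ is acyclic for $a\le0$, and $p^aB^+/\mathcal N^a$ is acyclic for $a\ge N$.*
3. *The inclusions $L_\alpha(\rho)[1/p]\to L_\alpha(\rho/p^j)[1/p]$ are quasi-isomorphisms for all $j\ge0$.*

*Proof.* Put $B=L_\alpha(\rho)$ and $B'^{\,i}=p^{-i}L^i_\alpha(p\rho)$. Both are subcomplexes of $L_\alpha$, by (5). We will retract the pair $(A,B^+)$ onto the pair $(B,B')$.

*Step 1: an exact Frobenius pullback.* Give $L_{p\alpha}$ the differential $\nabla_0=d+\varphi\omega_\alpha\wedge$, which preserves each $u$-part. Let $\pi:L_{p\alpha}\to L_\alpha$ be the projection to $u=0$ followed by $\varphi^{-1}$. Both $\varphi$ and $\pi$ are chain maps for $\nabla$ and $\nabla_0$.

On a part $u\ne0$, choose $l$ with $u_l\neq0$, and let $\iota$ be contraction with $x_l\partial/\partial x_l$. Then
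$$\nabla_0\iota+\iota\nabla_0=u_l+\Theta,$$
where $\Theta$ is multiplication by $\iota(\varphi\omega_\alpha)$ plus $p$ times an operator preserving every $\mathrm{Fil}^{p\alpha}_w\Omega$.

By (5) and (6), $\varphi\omega_\alpha\in L_0(\rho)\cap pL_0(0)$. So the geometric series for $(u_l+\Theta)^{-1}$ converges on $L_{p\alpha}(0)$. It preserves the closed lattices $L_{p\alpha}(b)$ for $0\le b\le\rho$.

Put $h=\iota(u_l+\Theta)^{-1}$ on this part, and $h=0$ on the part $u=0$. Since $\iota^2=0$, the operator $u_l+\Theta$ commutes with both $\iota$ and $\nabla_0$. Hence
$$\pi\varphi=1,\qquad\nabla_0h+h\nabla_0=1-\varphi\pi,\qquad h^2=h\varphi=\pi h=0.\tag{7}$$

*Step 2: perturbation.* Multiplication by $\theta$ preserves $L_{p\alpha}(\rho)$ and $L_{p\alpha}(\rho/p)$, and it does not change $\kappa$. By (4), it transforms $\nabla$ into $\nabla_0+\epsilon$, where $\epsilon=-d\mu\wedge$. We work with this differential on $L_{p\alpha}$ in Steps 2 and 3.

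By (5), the series $Z=\sum_{r\ge0}(-\epsilon h)^r\epsilon$ converges and has these properties:

- $Z$ preserves $B^+$;
- $Z$ maps $L_{p\alpha}(\rho/p)$ into $pL_{p\alpha}(\rho/p)$;
- $Z-\epsilon$ maps $L_{p\alpha}(\rho/p)$ into $p^2L_{p\alpha}(\rho/p)$.

The homological perturbation lemma [Cr] says that $\nabla'=\nabla+\pi Z\varphi$ is a differential on $L_\alpha$. It also says that
$$\varphi'=\varphi-hZ\varphi,\qquad\pi'=\pi-\pi Zh,\qquad h'=h-hZh$$
form a deformation retraction of $(L_{p\alpha},\nabla_0+\epsilon)$ onto $(L_\alpha,\nabla')$.

By (6), $\nabla'$ preserves $B$ and $B'$, and
$$\varphi'(B')\subset B^+,\qquad \pi'(B^+)\subset B',\qquad \pi'(A)\subset B,\qquad \varphi'(B^i)\subset p^iL^i_{p\alpha}(\rho/p).$$
Since $\varphi'$ is a chain map, the last inclusion gives $\varphi'(B)\subset A$. The homotopy $h'$ preserves $B^+$ and $L_{p\alpha}(\rho/p)$. As it has degree $-1$, it also preserves $A$. So we obtain compatible homotopy equivalences
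$$A\simeq B,\qquad B^+\simeq B',\qquad\mathcal N^a\simeq B\cap p^aB',\tag{8}$$
where the right sides carry $\nabla'$.

We claim that $\nabla'\equiv\nabla\pmod p$ on $B$. By (6), $\pi(Z-\epsilon)\varphi$ maps $B$ into $pB$. Also $\pi\epsilon\varphi(x)=-d(\pi\mu)\wedge x$, and $\pi\mu\in pL_0(\rho)$. This proves the claim, so $(B/\varpi,\nabla')=M_\alpha$.

Similarly, $\pi'-\pi$ maps $A$ into $pB$. By the description of the Cartier isomorphism above, $\pi\bmod\varpi$ equals $\kappa$ on $A$. Hence $\kappa=\pi'\bmod\varpi$.

*Step 3: relative position.* Let $e$ be a basis element of degree $i$ and weight $w$. By (2) and $p\rho=\rho+1$, the lattice $B\cap p^aB'$ is defined by the conditions
$$v(a_e)\ \ge\ \rho w+\bigl(a-(i-w)\bigr)_+ .\tag{9}$$
Its image in $B/\varpi$ is therefore $F^aM_\alpha$, with kernel $\varpi(B\cap p^{a-\delta}B')$. Together with (8), this proves part 1.

If $a\ge N$, then $p^aB'\subset B$, so $p^aB^+/\mathcal N^a$ is acyclic.

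If $a\le0$, put $Q=B/(B\cap p^aB')$. By (9), $Q$ is a product over weights of modules each killed by a power of $\varpi$. So $Q=\varprojlim Q/\varpi^jQ$. Moreover, $\varpi^jQ/\varpi^{j+1}Q\cong M_\alpha/F^{a-j\delta}$ is acyclic by Lemma 3. Hence $Q$ is acyclic, which proves part 2.

*Step 4: changing the growth.* We have $p^N\mathcal N^0\subset\mathcal N^N\subset\mathcal N^0$. So part 2 shows that
$$B^+[1/p]\to A[1/p]=L_{p\alpha}(\rho/p)[1/p]$$
is a quasi-isomorphism. Multiplication by $p$ permutes the classes of $\alpha$ modulo $\mathbb Z$, so part 3 holds for $j=1$ and every $\alpha$.

There is a unit $\upsilon\in L_0(\rho/p)$ with $d\log\upsilon=d\mu$. It is $(\varphi\tilde g/\tilde g^p)^\alpha$ times the exponential of the remaining terms of $\mu$, which lie in $pL_0(\rho/p)\cap p\varpi L_0(0)$. By (4) and (7),
$$\upsilon\theta^{-1}\varphi:\ (L_\alpha(b)[1/p],\nabla)\to (L_{p\alpha}(b/p)[1/p],\nabla)$$
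is a quasi-isomorphism for every $0<b\le\rho$. These maps commute with the inclusions, so part 3 follows by induction on $j$. ∎

## 4. Globalization

### An ambient space with Frobenius

Write each $\mathcal O(D_i)$ as a difference of very ample line bundles. We can then embed $X$ in a product $Y$ of projective spaces over $W(k)$ so that each $\mathcal O(D_i)$ is the restriction of a line bundle $\mathcal L_i$. For a divisor $G=\sum n_iD_i$, put $\mathcal L(G)=\bigotimes\mathcal L_i^{n_i}$.

Let $T$ be the open subset of the total space of
$$\bigoplus_i\mathcal L_i\ \oplus\ \bigoplus_j\mathcal L(\lfloor p^{-e_j}P\rfloor)\ \oplus\ \mathcal L(-\Delta)$$
on which the last coordinate is invertible. The sections $1\in\mathcal O(D_i)$, $f_j$ and $g$ give a closed immersion $X\to T_k$. The coordinate divisor $T_i$ belonging to $\mathcal L_i$ cuts out $D_i$.

Monomials in the fiber coordinates give rational functions $\mathbf f_j,\mathbf g$ on $T$ that extend $f_j,g$. Raising all coordinates to the $p$-th power gives a Frobenius lift $\varphi_T$ with
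$$\varphi_T\mathbf f_j=\mathbf f_j^p,\qquad\varphi_T\mathbf g=\mathbf g^p.$$

Let $\mathcal D$ be the $p$-completed divided power envelope of $X$ in $T$, tensored with $O$. Repeat the definitions of §2 with $\mathcal D$, $\Omega_T^\bullet(\log\sum T_i)$, $\mathbf f_j$ and $\mathbf g$. This gives complexes $C_\alpha(b)$, functorial in affine opens of $X$.

From now on put $B_\alpha=C_\alpha(\rho)$. Let $A_\alpha$ and $\mathcal N^a_\alpha=A_\alpha\cap p^aB_{p\alpha}$ be the subcomplexes of $C_{p\alpha}$ defined as in §3.

Fix a finite cover of $X$ by charts $V$ of the following kind. Each $V$ is cut out modulo $p$ by $y_1,\dots,y_c$ in an affine open of $T$ with étale coordinates $(x,y)$. Each $T_i$ meeting that open is defined by one of the $x_l$. Finite intersections of such charts are again of this kind. We write $H^n$ for Čech hypercohomology with respect to this cover.

On such a chart, $\mathcal D$ is the completed divided power polynomial ring $R\langle y\rangle$. We take for $\tilde f_j,\tilde g$ the restrictions of $\mathbf f_j,\mathbf g$ to $y=0$.

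**Lemma 5.** *Restriction to $y=0$ is a deformation retraction $C_\alpha\to L_\alpha$, compatible with the lattices of growth $b$ for all $0\le b\le\rho$.*

*Proof.* The standard contraction of the de Rham complex of $O\langle y\rangle$ acts only on the variables $y$, so it preserves weights. It proves the lemma for the connection pulled back from $y=0$. It remains to conjugate the given connection into that one.

Apply the contraction to the closed form $\sum_j dH_j(\mathbf f_j)$. We get
$$\sum_jdH_j(\mathbf f_j)-\sum_jdH_j(\tilde f_j)=d\eta,$$
where $\eta\in C_0(\rho)\cap\varpi C_0(0)$ vanishes at $y=0$. Its divided powers $\eta^{[r]}$ lie in $C_0(\rho)\cap\varpi^rC_0(0)$. Hence $(\mathbf g/\tilde g)^\alpha\sum_r\eta^{[r]}$ is a unit of $C_0(\rho)$ that equals $1$ at $y=0$. It gives the required conjugation. ∎

As in Step 2 above, this retraction also respects $A_\alpha$ and $\mathcal N^a_\alpha$. So Proposition 4 holds on each chart for the global complexes. The map $\kappa:A_\alpha\to M_\alpha$ and the reduction map $B_\alpha\to M_\alpha$ use only restriction to $X$ and the Cartier operator, so they are defined globally.

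Since $\mu=0$ on $T$, formula (4) shows that
$$\Phi=\theta^{-1}\varphi_T:\ C_\alpha\to C_{p\alpha}$$
is a chain map. It sends $B^i_\alpha$ into $p^iC^i_{p\alpha}(\rho/p)$, and hence sends $B_\alpha$ into $A_\alpha$.

**Proposition 6.**

1. *The map $\Phi:B_\alpha\to A_\alpha$ is a quasi-isomorphism on each chart.*
2. *The $O$-module $H^n(B_\alpha)$ is finitely generated, of rank at most $\sum_\lambda h^n_\lambda(\alpha)$.*
3. *There are isomorphisms $H^n(B_\alpha)[1/p]\cong H^n(C_\alpha(\rho/p))[1/p]\cong H^n_{\rm rig}(U,\mathcal E_\alpha)$, under which $\mathbf g^{(q-1)\alpha}\Phi^\nu$ is the Frobenius.*

*Proof.* (1) We have $\theta\equiv1$ in $C_0(\rho/p)/\varpi$, and $p^{-i}\varphi_T$ lifts the inverse Cartier operator on $i$-forms. So $\kappa\Phi$ is the reduction map $B_\alpha\to M_\alpha$. By Lemma 5 and Proposition 4, $\Phi$ is a quasi-isomorphism modulo $\varpi$. Both complexes are torsion-free and $\varpi$-adically complete, so $\Phi$ is a quasi-isomorphism.

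(2) The Čech complex of $B_\alpha$ is bounded, torsion-free and complete. By Lemmas 5 and 3, its reduction modulo $\varpi$ computes the hypercohomology of $F^0M_\alpha$. In each degree $n$ this has dimension at most $\sum_\lambda h^n_\lambda(\alpha)$. Both assertions follow.

(3) The first isomorphism follows from Proposition 4(3). For the second, define $L_\alpha^\dagger$ and $C_\alpha^\dagger$ by replacing $P$ with $P+D$ in the growth conditions, inverting $p$, and taking the union over $b>0$. Then $L^\dagger_\alpha$ is the overconvergent de Rham complex of $\mathcal E_\alpha$ on the frame $V\cap U\subset V\subset\operatorname{Spf}R$. The union $\bigcup_{b>0}L_\alpha(b)[1/p]$ is the logarithmic de Rham complex of $(\mathcal O(\lfloor\alpha\Delta\rfloor),\nabla)$, overconvergent along $P$ only.

We use the following comparison theorem [CT, Theorem 1.1.1]. Consider a log-isocrystal on a smooth formal scheme with a strict normal crossing divisor $D$, overconvergent along $P$. Suppose that, along each component of $D$ not contained in $P$, no exponent is a positive integer, and no exponent or difference of exponents is a $p$-adic Liouville number. Then its logarithmic cohomology equals its cohomology overconvergent along all of $D$.

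Our connection is the tensor product of an overconvergent isocrystal on $X\setminus P$ and a logarithmic Kummer isocrystal. Its exponents along those components are the fractional parts of the coefficients of $\alpha\Delta$. They lie in $\mathbb Z_{(p)}\cap[0,1)$, so the theorem applies. Combining it with Proposition 4(3), we find that
$$L_\alpha(\rho)[1/p]\to L^\dagger_\alpha\quad\text{is a quasi-isomorphism.}\tag{10}$$
The retraction of Lemma 5 also applies to $C^\dagger_\alpha$. Hence $H^n(B_\alpha)[1/p]=H^n(C^\dagger_\alpha)$.

Rigid cohomology is the cohomology of the overconvergent de Rham complex on the tube of $X$ in the completion of $T$ [LS]. Restrict this complex to a closed tube of radius $r$, with $\max(|\varpi|,|p|^\rho)<r<1$. This closed tube is stable under $\varphi_T$, and its parts over our charts are affinoid. Since $|I!|/r^{|I|}$ is bounded over multi-indices $I$, sections over those parts map to $C^\dagger_\alpha$.

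We obtain a Frobenius-equivariant map from the complex computing rigid cohomology to the Čech complex of $C^\dagger_\alpha$. Over each chart, both sides restrict quasi-isomorphically to $L^\dagger_\alpha$ along $y=0$. For the source this is independence of the frame [LS], and for the target it is Lemma 5. So the map is a quasi-isomorphism. ∎

## 5. Lengths, minors and the proof of Theorem 1

Normalize the length $\ell$ of $O$-modules by $\ell(O/p)=1$, so that $\ell(k)=\delta$. Put
$$S_a(\alpha)=\sum_\lambda(a-\lambda)_+\,h^n_\lambda(\alpha),\qquad S'_a(\alpha)=\sum_\lambda(\lambda-a)_+\,h^n_\lambda(\alpha).$$

**Proposition 7.** *For $a\in\delta\mathbb Z$,*
$$\ell\,H^n(A_\alpha/\mathcal N^a_\alpha)\le S_a(\alpha),\qquad\ell\,H^n(p^aB_{p\alpha}/\mathcal N^a_\alpha)\le S'_a(\alpha).$$

*Proof.* We omit the subscripts and write $B^+=B_{p\alpha}$. Since $\varpi A\cap\mathcal N^a=\varpi\mathcal N^{a-\delta}$, there is an exact sequence
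$$0\to A/\mathcal N^{a-\delta}\xrightarrow{\ \varpi\ }A/\mathcal N^a\to A/(\varpi A+\mathcal N^a)\to0.$$
By Proposition 4(1), $\kappa$ is a quasi-isomorphism from the last term to $M/F^aM$. By Lemma 3, its $H^n$ has length at most $\delta\sum_{\lambda<a}h^n_\lambda=S_a-S_{a-\delta}$. The complex $A/\mathcal N^a$ is acyclic for $a\le0$, so the first inequality follows by induction on $a$.

For the second inequality, use the exact sequence
$$0\to\mathcal N^a/\varpi\mathcal N^{a-\delta}\to p^aB^+/\varpi\mathcal N^{a-\delta}\to p^aB^+/\mathcal N^a\to0.$$
The middle term is isomorphic to $p^{a-\delta}B^+/\mathcal N^{a-\delta}$. The first term is quasi-isomorphic to $F^aM$, whose $H^n$ has length at most $\delta\sum_{\lambda\ge a}h^n_\lambda=S'_{a-\delta}-S'_a$. The last term is acyclic for $a\ge N$. Now use descending induction on $a$. ∎

*Proof of Theorem 1.* Let $\Lambda_j$ be the image of $H^n(B_{p^j\alpha})$ in $H^n_{\rm rig}(U,\mathcal E_{p^j\alpha})$. By Proposition 6, each $\Lambda_j$ is a lattice, and $\Phi$ is a semilinear bijection between consecutive cohomology groups. The bound on $\beta$ follows from Proposition 6(2).

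The lattice $\Phi\Lambda_j$ is the image of $H^n(A_{p^j\alpha})$. The image of $H^n(\mathcal N^a_{p^j\alpha})$ lies in $\Phi\Lambda_j\cap p^a\Lambda_{j+1}$. So Proposition 7 gives
$$\ell\,\frac{\Phi\Lambda_j}{\Phi\Lambda_j\cap p^a\Lambda_{j+1}}\le S_a(p^j\alpha),\qquad\ell\,\frac{p^a\Lambda_{j+1}}{\Phi\Lambda_j\cap p^a\Lambda_{j+1}}\le S'_a(p^j\alpha).\tag{11}$$

We now form the analogue of the $r$-step Nygaard filtration used in [Ya], allowing a different index at each step. Choose $a_0,a_1,\ldots\in\delta\mathbb Z$, and let $\Phi_j=\varpi^{-a_j/\delta}\Phi$ be the divided Frobenius. Put
$$\Lambda^{(r)}=\{x\in\Lambda_0:\ \Phi_{j-1}\cdots\Phi_0x\in\Lambda_j\ \text{ for }1\le j\le r\}.$$
The map $\Phi_{r-1}\cdots\Phi_0$ embeds $\Lambda^{(r)}/\Lambda^{(r+1)}$ into $\Lambda_r/(\Lambda_r\cap\Phi_r^{-1}\Lambda_{r+1})$. By (11),
$$\ell(\Lambda_0/\Lambda^{(\nu)})\le S:=\sum_{j<\nu}S_{a_j}(p^j\alpha).$$
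Consequently $p^S\bigwedge^t\Lambda_0\subset\bigwedge^t\Lambda^{(\nu)}$.

Multiplication by $\mathbf g^{(q-1)\alpha}$ identifies $\Lambda_\nu$ with $\Lambda_0$. So the linear Frobenius maps $\Lambda^{(\nu)}$ into $p^{a_0+\dots+a_{\nu-1}}\Lambda_0$. Every $t\times t$ minor of its matrix in a basis of $\Lambda_0$ therefore has valuation at least $t\sum_j a_j-S$. The same bound holds for every eigenvalue of its $t$-th exterior power. Thus
$$\nu(s_1+\dots+s_t)\ \ge\ \sum_{j<\nu}\bigl(ta_j-S_{a_j}(p^j\alpha)\bigr).$$
Take $a_j$ to be the $t$-th smallest Hodge slope of $p^j\alpha$. The $j$-th summand is then $\mathrm{Low}_{p^j\alpha}(t)$, which proves the first inequality.

Now apply the same argument to $\Phi^{-1}$, with indices $-a_j$ and the second bound in (11). It gives
$$\nu(s_{\beta-t+1}+\dots+s_\beta)\ \le\ \sum_{j<\nu}\bigl(ta_j+S'_{a_j}(p^j\alpha)\bigr).$$
Take $a_j$ to be the $t$-th largest Hodge slope. The $j$-th summand is then $\mathrm{High}_{p^j\alpha}(t)$. ∎

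## 6. Proof of Theorem 2

We may assume that $U$ is connected. By resolution of singularities, choose a smooth projective compactification $X/K$ with strict normal crossing boundary $D$, on which $f$ extends to a morphism to $\mathbb P^1$. Let $P$ be its pole divisor.

By [Yu, Corollary 1.4], twisted de Rham cohomology is computed by the complex
$$\bigl(\Omega^i_X(\log D)(iP),\ d+df\bigr)_{i\ge0}.\tag{12}$$
By [ESY, Theorem 1.2.2], the graded piece of index $\lambda$ of the irregular Hodge filtration on $H^n_{\rm dR}(U,d+df)$ is $\mathbb H^n(X,\mathrm{Gr}^\lambda_0)$. Call its dimension $h^n_\lambda$. Multiplying $f$ by a nonzero constant does not change these numbers.

Spread out the data, and discard finitely many primes so that the following hold at each remaining $\mathfrak p$.

- The prime $\mathfrak p$ is unramified over an odd $p$ that divides no nonzero multiplicity of $P$.
- The model of $X$ is smooth and projective, $D$ has relative strict normal crossings, and $f$ generates $\mathcal O(P)$ along $P$.
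- The Hodge numbers of the reduction equal $h^n_\lambda$.

The last condition can be arranged by generic flatness and base change, because only finitely many $\lambda\in[0,N]$ occur. The first two conditions make the reduction clean, since $df/f$ has nonzero residue along each component of $P$. By Theorem 1, it now suffices to show that $\beta=\sum_\lambda h^n_\lambda$.

Use charts on the $p$-adic completion of the model over $O$, with $\tilde f_0=f$. The complexes $B=L_0(\rho)$ now glue. By (10), they compute rigid cohomology after inverting $p$.

Put $\gamma=\gamma_0$. For $p$ odd and $l\ge1$, we have $p^l-1-l\ge1$. So (1) gives $H_0(f)-\gamma f\in pL_0(\rho)$. Its exponential is a unit of $L_0(\rho)$ congruent to $1$ modulo $p$, and it conjugates $\nabla$ into $d+\gamma\,df$.

For this differential, the forms of degree $i$ and weight at most $i$ make up a subcomplex $B_{\le}\subset B$. On each chart, $B/B_\le$ is torsion-free and complete, with reduction $M_0/F^0M_0$. It is therefore acyclic by Lemma 3.

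Finally, $B_\le[1/p]$ is the completed version of (12) for the function $\gamma f$. By formal GAGA and the cited degeneration, its $n$-th hypercohomology has dimension $\sum_\lambda h^n_\lambda$. This proves $\beta=\sum_\lambda h^n_\lambda$.

For compact supports, apply the result to $-f$ in degree $2N-n$. Poincaré duality replaces each Frobenius slope $s$ by $N-s$ [Ke], and each Hodge slope $\lambda$ by $N-\lambda$ [Yu, §2]. This operation preserves the order of polygons with common endpoints. ∎

## 7. Examples

**Gauss sums.** Take $U=\mathbb G_m$, $f=g=x$ and $0<\alpha<1$. The only nonzero Hodge number is $h^1_{1-\alpha}(\alpha)=1$. The two bounds in Theorem 1 coincide and give
$$s_1=\frac1\nu\sum_{j<\nu}\bigl(1-\{p^j\alpha\}\bigr).$$
This is Stickelberger's theorem. It shows that the average over $j$ in Theorem 1 is necessary.

**Arbitrary surfaces.** Let $X$ be a smooth projective geometrically connected surface, and let $D$ be a smooth ample curve of genus $g_D$. Take $p\nmid e$ and $f\in\Gamma(X,\mathcal O(eD))$ whose restriction to $\mathcal O_D(eD)$ has only simple zeros. Then $f$ is clean for $P=eD$. For $0<j<e$,
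$$\mathrm{Gr}_0^{j/e}\simeq\mathcal O_D(-jD)[-1],\qquad\mathrm{Gr}_0^{2-j/e}\simeq\Omega^1_D(jD)[-2].$$
By Riemann–Roch, the nonintegral slopes of the degree-two bound are $j/e$ and $2-j/e$, each with multiplicity $jD^2+g_D-1$. For a line in $\mathbb P^2$, these are the multiplicities $j-1$ in the Adolphson–Sperber bound.

## References

- [AS1] A. Adolphson, S. Sperber, *Exponential sums and Newton polyhedra: cohomology and estimates*, Ann. of Math. 130 (1989).
- [AS2] A. Adolphson, S. Sperber, *Twisted exponential sums and Newton polyhedra*, J. reine angew. Math. 443 (1993).
- [BO] P. Berthelot, A. Ogus, *Notes on Crystalline Cohomology*, Princeton, 1978.
- [CT] D. Caro, N. Tsuzuki, *Overholonomicity of overconvergent F-isocrystals over smooth varieties*, Ann. of Math. 176 (2012); arXiv:0803.2105.
- [Cr] M. Crainic, *On the perturbation lemma, and deformations*, arXiv:math/0403266.
- [De] P. Deligne, *Théorie de Hodge irrégulière*, in *Singularités irrégulières*, Soc. Math. France, 2007.
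- [ESY] H. Esnault, C. Sabbah, J.-D. Yu, *$E_1$-degeneration of the irregular Hodge filtration*, J. reine angew. Math. 729 (2017); arXiv:1302.4537.
- [EL] J.-Y. Étesse, B. Le Stum, *Fonctions L associées aux F-isocristaux surconvergents I*, Math. Ann. 296 (1993).
- [FSY] J. Fresán, C. Sabbah, J.-D. Yu, *Hodge theory of Kloosterman connections*, Duke Math. J. 171 (2022).
- [Ka] K. Kato, *Class field theory, D-modules, and ramification on higher dimensional schemes I*, Amer. J. Math. 116 (1994).
- [Ke] K. Kedlaya, *Finiteness of rigid cohomology with coefficients*, Duke Math. J. 134 (2006).
- [KM1] J. Kramer-Miller, *p-adic estimates of exponential sums on curves*, Algebra Number Theory 15 (2021).
- [KM2] J. Kramer-Miller, *p-adic estimates of abelian Artin L-functions on curves*, arXiv:2006.04936.
- [LS] B. Le Stum, *Rigid Cohomology*, Cambridge, 2007.
- [LW] C. Liu, D. Wei, *The L-functions of Witt coverings*, Math. Z. 255 (2007).
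- [Ma] B. Mazur, *Frobenius and the Hodge filtration (estimates)*, Ann. of Math. 98 (1973).
- [Ny] N. Nygaard, *Slopes of powers of Frobenius on crystalline cohomology*, Ann. Sci. ÉNS 14 (1981).
- [QX] Y. Qin, D. Xu, *Irregular Hodge filtration of hypergeometric differential equations*, arXiv:2308.05138.
- [Ya] Y. Yang, *Hodge and Hodge–Witt polygons under specialization*, arXiv:2610.05892.
- [Yu] J.-D. Yu, *Irregular Hodge filtration on twisted de Rham cohomology*, Manuscripta Math. 144 (2014); arXiv:1203.2338.
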